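\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\let\le\leqslant \let\ge\geqslant \let\phi\varphi
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\bB}{\mathbf B}
\newcommand{\Log}{\operatorname{Log}}
\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}{Proposition}[section]
\newtheorem{LEM}{Lemma}[section]
\newtheorem*{COR*}{Corollary}
\theoremstyle{definition}
\newtheorem*{DEF*}{Definition}
\theoremstyle{remark}
\newtheorem*{REM*}{Remark}
\numberwithin{equation}{section}

\title[The unitary dual of current groups]{The unitary dual of the current
group $O(n,1)^X$\\ and of other semisimple current groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Let $(X,m)$ be a finite measure space and let $G$ be a Lie group. The bounded
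measurable maps $X\to G$, multiplied pointwise, form the current group $G^X$.
If $m$ has no atoms, a current cannot be evaluated at a point, and it is not
obvious that $G^X$ has any nontrivial irreducible unitary representations
compatible with $m$. Vershik, Gelfand and Graev \cite{VGG1,VGG2} found such
representations, now called basic, for $SO(n,1)$ and $SU(n,1)$; see also
\cite{Ber,Del}. In \cite{VG}, Vershik and Graev realized the basic
representation of $O(n,1)^X$ in the $L^2$ space over the generalized Lebesgue
measure. In this commutative model the unipotent currents act by
multiplication, and the parabolic currents already act irreducibly. The
construction later grew into the theory of integral models \cite{VG2}.

These results concern particular representations. We prove that there are no
others. If $m$ has no atoms, then \emph{every} nontrivial irreducible unitary
representation of $O(n,1)^X$ that is continuous under bounded convergence in
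measure is the basic representation attached to a unique finite measure
$\sigma\ll m$. Hence it has a commutative model and remains irreducible on the
parabolic currents (Theorem~\ref{thm:O}).

In fact we find the unitary dual of $G^X$ for every connected semisimple Lie
group $G$, with arbitrary center, and every finite measure $m$
(Theorem~\ref{thm:main}). The irreducible representations are exactly the products
\[
U^\psi(g)\otimes\bigotimes_{a}\pi_a(g(a)).
\]
Here $a$ runs over the atoms of $m$, the $\pi_a$ are irreducible
representations of $G$ subject to a summability condition, and $U^\psi$ is a
continuous tensor product determined by an integrable function $\psi$ with
values in an explicit finite-dimensional cone. Every factor representation is
a multiple of one of these.

The measure can then be removed from the hypotheses. For any compact space
$Y$, the same description holds for the identity component of the group
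$C(Y,G)$ of continuous currents, with the topology of uniform convergence
(Theorem~\ref{thm:cont}). This covers continuous loop groups, and also $G^X$
itself with the uniform topology.

The earlier classification theorems known to us impose a condition on the
representation. Araki \cite{Ar} and Guichardet \cite{Gu} describe factorizable
representations. Olshanski \cite{Ol1} treats spherical functions and
characters of $U(\infty)^X$. Neeb and Sepp\"anen \cite{NS} and Janssens and
Neeb \cite{JN} classify, for compact $G$, the irreducible representations that
are continuous in the operator norm. An unconditional classification was
obtained by Solecki \cite{So} for the circle group, both for measurable currents
and for continuous currents on a zero-dimensional compact metrizable space.

Our main step (Section~4) shows that a spherical vector exists automatically
once finitely many atoms are removed. The restriction of a representation to
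the currents with values in the maximal compact subgroup is graded by a
``number of particles''. On the lowest level of this grading the positions of
the particles turn out to be central, so in a factor representation the
particles sit at atoms. The use of a lowest level, of limits of Gelfand pairs,
and of the multiplicativity of spherical functions is modelled on the theory
of infinite-dimensional classical groups \cite{Ol2}. The use of factorization
theorems for operators with values in $L^0$ to produce a measure on $Y$
(Section~6) goes back, for the circle group, to \cite{So}.

In the appendices we show that for groups with finite center all
representations of $G^X$, factorial or not, are of type~I, and we comment on a
formula in \cite{VG}.

\section{Preliminary definitions and formulas}

\subsection{Currents and their representations}
Sets and maps on $X$ are measurable and are taken modulo null sets. A current
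is bounded if its values lie in a compact subset of $G$. Partitions are
finite, and limits over partitions are taken along refinement. We write $X_c$
for the nonatomic part of $X$. For each $\delta>0$, the space $X$ has a
partition into atoms and sets of measure at most $\delta$.

For $A\subset X$, let $G^A$ be the subgroup of currents equal to $e$ outside
$A$. For $g\in G$, let $g_A\in G^A$ be the current equal to $g$ on $A$. The
currents constant on the cells of a partition $\alpha$ form a group
$G_\alpha\cong G^{|\alpha|}$. Elements of these groups are called step
currents. We write $g_k\to g$ if the currents $g_k$ take values in one compact
set and converge to $g$ in measure. Every current is a limit of step currents.

\begin{DEF*}
A unitary representation $\pi$ of $G^X$ in a Hilbert space $H$ is
\emph{$m$-continuous} if $g_k\to g$ implies $\pi(g_k)\to\pi(g)$ strongly.
\end{DEF*}

Representations of $G^X$ are assumed to be nonzero, unitary and
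$m$-continuous. For $v\in H$ and a compact set $C\ni e$, the definition gives
\begin{equation}\label{small}
\sup\{\|\pi(g)v-v\|:\ g\in G^A,\ g(X)\subset C\}\to0\qquad\text{as }m(A)\to0.
\end{equation}
Since conjugation preserves convergence, the cyclic representation defined by
an $m$-continuous positive definite function is $m$-continuous. We put
$M=\pi(G^X)''$ and $M_A=\pi(G^A)''$, and we write $\|u\|_C=\sup_C|u|$ for a
function $u$ on $G$.

\subsection{The group $G$ and its subgroup $K$}
In Sections 2--5, $G$ is a connected semisimple Lie group or $O(n,1)$,
$n\ge2$, and $Z$ is its center. These groups are of type~I \cite{HC}. In the
connected case, $K$ is the inverse image of a maximal compact subgroup of
$G/Z$. For $O(n,1)$ we take $K=O(n)\times O(1)$.

The quotient $K/Z$ is compact, and $dk$ denotes normalized Haar measure. The
group $K$ is the direct product of a compact group and a vector group $V$; let
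$p\colon K\to V$ be the projection. Fix a torsion-free subgroup $Z_0\subset Z$
of finite index. Then $p$ embeds $Z_0$ as a lattice in $V$. If $Z$ is finite,
then $V$, $Z_0$ and the adapted characters introduced in \S3.1 are trivial.

\begin{LEM}\label{lem:gelfand}
Let $\chi$ be a unitary character of $K^l$, trivial if $G=O(n,1)$. In any
unitary representation of $G^l$, the compressions of the representation
operators to the $\chi$-eigenspace of $K^l$ commute. In an irreducible
representation this eigenspace has dimension at most one.
\end{LEM}

\begin{proof}
This is Gelfand's argument. We may assume that $Z^l$ acts by $\chi$ and, in the
connected case, that $G$ is simply connected. Write $G=K\exp(\mathfrak a)K$.
There is an antiautomorphism of $G^l$ that preserves $K^l$ and $\chi$ and fixes
$\exp(\mathfrak a)^l$ pointwise. On $O(n,1)$ and on non-Hermitian simple
factors it is $g\mapsto\theta(g)^{-1}$, where $\theta$ is the Cartan
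involution. On a Hermitian factor we compose this map with the automorphism
induced by complex conjugation of the bounded symmetric domain, chosen to fix
the flat $\exp(\mathfrak a)K/K$ pointwise. That automorphism acts by $-1$ on
the center of the Lie algebra of $K$.

The antiautomorphism fixes every function with $f(kgk')=\chi(kk')^{-1}f(g)$.
Hence the continuous functions of this kind with compact support modulo $Z^l$
commute under convolution over $(G/Z)^l$. The compressions in question are
strong limits of the operators of such functions.
\end{proof}

\subsection{Canonical exponents}
\begin{DEF*}
A \emph{canonical exponent} is a continuous function $\psi\colon G\to\CC$ such that
\begin{itemize}
\item[(C1)] $e^{-t\psi}$ is positive definite for all $t>0$;
\item[(C2)] $\psi(kg)=\psi(gk)=\psi(k)+\psi(g)$ for $k\in K$, $g\in G$;
\item[(C3)] $\int_{K/Z}\bigl(\psi(gkh)-\psi(k)\bigr)\,dk=\psi(g)+\psi(h)$ for $g,h\in G$.
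\end{itemize}
These functions form a convex cone $\cC(G)$.
\end{DEF*}

We have $\psi(e)=0$ and $\operatorname{Re}\psi\ge0$, and $\psi|_K$ is a
homomorphism into $i\RR$. By Schoenberg's theorem, (C1) says that $\psi$ is
conditionally negative definite. For bi-invariant functions, (C3) singles out
the Gaussian term of the L\'evy--Khintchin formula of Faraut and Harzallah \cite{FH}.

There are two families of examples. First let $G/K$ be the real hyperbolic
space of dimension $n$, and let $r$ be the distance from $K$ to $gK$. The
spherical functions
$\phi_s(g)=\int_{S^{n-1}}(\cosh r-\omega_1\sinh r)^{-s}d\omega$, with
$d\omega$ normalized, are positive definite for $0\le s\le n-1$. Put
\begin{equation}\label{Q}
Q(g)=\lim_{s\downarrow0}\frac{1-\phi_s(g)}s
=\int_{S^{n-1}}\log(\cosh r-\omega_1\sinh r)\,d\omega .
\end{equation}
Conditions (C1) and (C2) are clear, and (C3) is the derivative at $s=0$ of the
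identity $\int\phi_s(gkh)\,dk=\phi_s(g)\phi_s(h)$.

Next let $G$ be the universal cover of $SU(n,1)$, defined by the form
$|z_1|^2+\dots+|z_n|^2-|z_{n+1}|^2$. Let $\psi_+(g)$ be the continuous branch
of $\log g_{n+1,n+1}$ vanishing at $e$, and let $\psi_-=\overline{\psi_+}$. If
$z_g=g\cdot0$ is the corresponding point of the unit ball in $\CC^n$, then
\begin{equation}\label{ball}
\psi_+(h^{-1}g)=\overline{\psi_+(h)}+\psi_+(g)+\log(1-\langle z_g,z_h\rangle).
\end{equation}
This gives (C2). It gives (C1) because the kernels
$(1-\langle z,w\rangle)^{-t}$ are positive definite, and (C3) because
$\log(1-\langle kz,w\rangle)$ has mean zero over $k$. Thus $\psi_\pm\in\cC(G)$.

\begin{PROP}\label{prop:cone}
We have $\cC(O(n,1))=\RR_{\ge0}Q$. If $G$ is simply connected, then $\cC(G)$ is
generated by the following linearly independent functions
$\psi^1,\dots,\psi^q$: the function $Q$ for each simple factor with Lie algebra
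$\mathfrak{so}(n,1)$, $n\ge3$, and the two functions $\psi_\pm$ for each simple
factor with Lie algebra $\mathfrak{su}(n,1)$, $n\ge1$. For a central subgroup
$\Gamma$, the cone $\cC(G/\Gamma)$ consists of the elements of $\cC(G)$ that
vanish on $\Gamma$.
\end{PROP}

\begin{proof}
The last assertion follows from (C2). If $g$ and $h$ lie in complementary
direct factors of $G$, then (C2) and (C3) give $\psi(gh)=\psi(g)+\psi(h)$. So
it suffices to consider $O(n,1)$ and simply connected simple groups.

If the Lie algebra is neither $\mathfrak{so}(n,1)$ nor $\mathfrak{su}(n,1)$,
then $G$ has property~(T), and $S=\sup\operatorname{Re}\psi$ is finite
\cite[Chapters 2 and 3]{BHV}. By (C3), $2S\le S$, so $S=0$. Then $e^{-\psi}$ is
a character of $G$, and $\psi=0$.

In the remaining cases $G/K$ has rank one. For a continuous radial function
$u$ on $G/K$, condition (C3) says that the mean of $u$ over the sphere of
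radius $r$ about any point $x$ is $u(x)+u(r)$. Convolution with a smooth radial
bump function shows that $u$ is smooth. Letting $r\to0$ shows that $\Delta u$
is constant. Since $u$ vanishes at the origin and radial harmonic functions are
constant, such functions $u$ form a space of dimension at most one. This
settles $O(n,1)$ and $\mathfrak{so}(n,1)$, $n\ge3$, where $K$ is compact and
hence $\psi|_K=0$.

For $\mathfrak{su}(n,1)$, subtracting a multiple of $\psi_+-\psi_-$ makes $\psi$
bi-invariant, hence proportional to $\psi_++\psi_-$. So $\psi=a\psi_++b\psi_-$.
By (C1) and \eqref{ball}, the kernel
\[
\psi(h^{-1})+\psi(g)-\psi(h^{-1}g)
=\sum_{j\ge1}\frac{a\langle z_g,z_h\rangle^j+b\langle z_h,z_g\rangle^j}{j}
\]
is positive definite. Its Fourier coefficients on a circle $\{e^{it}z\}$,
$z\ne0$, show that $a,b\ge0$.
\end{proof}

\section{Construction of irreducible representations of $G^X$}

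The representations in this section are essentially known
\cite{VGG1,VGG2,Ber,Del,Gu}. We give proofs because the same computations are
needed for completeness.

\subsection{The projections $P_A$}
A character $\chi$ of $K^X$ is \emph{adapted} to $\pi$ if
$\pi(z)=\chi(z)\cdot1$ for all $z\in Z_0^X$ and
\[
\chi(k)=\exp\Bigl(i\int_X\langle p(k(x)),d\tau(x)\rangle\Bigr)
\]
for some $V^*$-valued measure $\tau\ll m$. Given such a character, put
$\rho(k)=\chi(k)^{-1}\pi(k)$. This representation of $K^X$ is trivial on
$Z_0^X$. Let $P_A\in M_A$ be the projection onto the $\rho(K^A)$-fixed vectors,
and let $P=P_X$.

For disjoint $A,B$ we have $P_{A\cup B}=P_AP_B=P_BP_A$, so all the $P_A$
commute. They also commute with $\pi(K^X)$, since $K^A$ is normal in $K^X$. The
vector $P_Av$ lies in the closed convex hull of $\rho(K^A)v$, and $K/Z_0$ is
compact. Hence \eqref{small}, applied to $\rho$, gives
\begin{equation}\label{Psmall}
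P_A\to1\quad\text{strongly as }m(A)\to0.
\end{equation}
Since step currents are dense, the projections
$P^\beta=\int_{(K/Z_0)^\beta}\rho(k)\,dk$ onto the $\rho(K_\beta)$-fixed
vectors decrease strongly to $P$. Thus, if $\Phi(g)=\langle\pi(g)v,v\rangle$, then
\begin{equation}\label{average}
\langle\pi(g)P\pi(h)v,v\rangle
=\lim_\beta\int_{(K/Z_0)^\beta}\Phi(gkh)\chi(k)^{-1}dk .
\end{equation}
The next lemma computes such limits.

\begin{LEM}\label{lem:mean}
Let $B\mapsto\psi_B$, $B\subset X_c$, be a finitely additive set function whose
values are continuous functions on $G$ satisfying {\rm(C2)}. Suppose that for
each compact set $C$
\begin{equation}\label{bounds}
\lim_{m(B)\to0}\|\psi_B\|_C=0,\qquad
\sup_\beta\sum_{B\in\beta}\|\psi_B\|_C<\infty ,
\end{equation}
where $\beta$ runs over the partitions of $X_c$. Then for $A\subset X_c$ and
$g,h\in G$, along the partitions $\beta$ of $A$,
\[
\lim_\beta\prod_{B\in\beta}\int_{K/Z}e^{\psi_B(k)-\psi_B(gkh)}dk
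=\exp\int_{K/Z}\bigl(\psi_A(k)-\psi_A(gkh)\bigr)dk .
\]
\end{LEM}

\begin{proof}
Put $u_B(k)=\psi_B(k)-\psi_B(gkh)$. As $K/Z$ is compact and $A$ has no atoms,
\eqref{bounds} gives $\sum_{B\in\beta}\|u_B\|_\infty^2\to0$. It remains to
multiply the relations $\int e^{u_B}=\exp(\int u_B+O(\|u_B\|_\infty^2))$.
\end{proof}

\subsection{Continuous tensor products}
Let $\psi\colon x\mapsto\psi_x$ be an integrable map from $X_c$ to the
finite-dimensional cone $\cC(G)$. Put $\psi_A=\int_A\psi_x\,dm(x)\in\cC(G)$ and
\begin{equation}\label{Phi}
\Phi^\psi(g)=\exp\Bigl(-\int_{X_c}\psi_x(g(x))\,dm(x)\Bigr).
\end{equation}
This function is $m$-continuous by dominated convergence. It is positive
definite on each $G_\alpha$ by (C1), hence on $G^{X_c}$. Let $U^\psi$ be the
corresponding cyclic representation of $G^{X_c}$, with cyclic vector $v$.

\begin{PROP}\label{prop:U}
The representation $U^\psi$ is irreducible, and its equivalence class
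determines $\psi$ almost everywhere.
\end{PROP}

\begin{proof}
Take $X=X_c$. By (C2), $v$ is an eigenvector of $K^X$ with character
$\chi=\Phi^\psi|_{K^X}$. This character is adapted, because $v$ is cyclic and
$Z_0^X$ is central. By \eqref{average}, Lemma~\ref{lem:mean} and (C3),
\[
\langle U^\psi(g)PU^\psi(h)v,v\rangle=\Phi^\psi(g)\Phi^\psi(h)
\]
for step currents $g,h$. For $g=h^{-1}$ this says that $PU^\psi(h)v\in\CC v$.
Hence $P\in M$ is the projection onto $\CC v$. An operator in $M'$ therefore
has the cyclic vector $v$ as an eigenvector, and so is scalar.

Suppose that $U^\psi\cong U^{\psi'}$. Then $\chi=\chi'$ on $Z_0^X$, so
$\tau-\tau'$ takes values in the lattice dual to $p(Z_0)$. As $m$ has no atoms,
$\tau=\tau'$. The $\chi$-eigenvector is unique up to a scalar, so
$\Phi^\psi=\Phi^{\psi'}$. Taking logarithms on sets of small measure gives
$\psi_A=\psi'_A$ for all $A$.
\end{proof}

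\subsection{Discrete tensor products}
\begin{DEF*}
A finite or countable family $(\pi_a)$ of irreducible unitary representations
of $G$ is \emph{summable} if there are unit vectors $v_a$, all but finitely
many of them eigenvectors of $K$, such that
\[
\sum_a\bigl\|1-\langle\pi_a(\cdot)v_a,v_a\rangle\bigr\|_C<\infty
\quad\text{for every compact }C\subset G.
\]
\end{DEF*}

Let $a$ run over the atoms of $X$. For a summable family, the operators
$\bigotimes_a\pi_a(g(a))$ are defined on the tensor product stabilized by the
vectors $v_a$. This representation is irreducible, since its von Neumann
algebra contains all operators acting in a single factor. It is
$m$-continuous, by dominated convergence applied to the matrix element of
$\bigotimes v_a$.

Its class does not depend on the vectors $v_a$. Indeed, for two choices the
eigencharacters $\chi_a,\chi'_a$ tend to $1$ locally uniformly and agree on $Z$.
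Their ratio is a character of the compact group $K/Z$, so $\chi_a=\chi_a'$ for
all but finitely many $a$. For $O(n,1)$ both are eventually trivial. By
Lemma~\ref{lem:gelfand}, $v_a$ and $v'_a$ are then proportional.

\section{The restriction of a representation to $K^X$}

\subsection{Existence of an adapted character}
If $Z$ is finite, then $\chi=1$ is adapted to every representation. In general
we have the following.

\begin{LEM}\label{lem:adapted}
Every factor representation has an adapted character.
\end{LEM}

\begin{proof}
The dual group of $Z_0$ is $V^*/\Lambda$ for a lattice $\Lambda$. The operators
$\pi(z_A)$, $z\in Z_0$, are scalar. They define an additive set function
$c(A)\in V^*/\Lambda$ that tends to $0$ with $m(A)$. Choose a ball $W$ about $0$
with $3W\cap\Lambda=\{0\}$, and $\delta>0$ such that $c(B)$ has a
representative $\tau(B)\in W$ whenever $m(B)\le\delta$. On the subsets of a
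set of measure at most $\delta$, the function $\tau$ is additive and tends to
$0$ with $m$, so it is an absolutely continuous measure. Partition $X$ into
such sets and finitely many atoms, and on each of these atoms let $\tau$ be
any representative of $c$.
\end{proof}

\subsection{The number of particles}
Let $\pi$ be any representation with an adapted character. Regard the commuting
projections $P_B$ as functions on a measure space, and write $[\,\cdot\,]$ for
the projection defined by a condition. For a partition $\alpha$ of a set $A$,
put
\[
N_\alpha=\sum_{B\in\alpha}(1-P_B).
\]
These operators increase under refinement. Let $N_A$ be their essential
supremum, with values in $\{0,1,\dots,\infty\}$; that is,
$[N_A\le j]=\inf_\alpha[N_\alpha\le j]$. The spectral projections of $N_A$ lie
in $M_A$. Moreover $[N_A=0]=P_A$, and $N_{A\cup B}=N_A+N_B$ for disjoint $A,B$.

\begin{LEM}\label{lem:finite}
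There is an integer $j$ with $[N_X\le j]\ne0$.
\end{LEM}

\begin{proof}
Fix a unit vector $v$. By \eqref{Psmall}, there is $\delta>0$ such that
$\|P_Bv\|^2\ge1/2$ whenever $m(B)\le\delta$. Choose $t\in(0,1)$ with
$t\,m(X)\le\delta/2$. Given a partition $\alpha$ of $X$, form a random set $B$
by keeping each cell independently with probability $t$. By Markov's
inequality, $m(B)\le\delta$ with probability at least $1/2$. Also
\[
\mathbb E\,P_B=\prod_{A\in\alpha}\bigl(1-t(1-P_A)\bigr)=(1-t)^{N_\alpha}.
\]
Therefore
\[
\tfrac14\le\langle(1-t)^{N_\alpha}v,v\rangle\le\|[N_\alpha\le j]v\|^2+(1-t)^{j+1}.
\]
Choose $j$ with $(1-t)^{j+1}\le1/8$ and pass to the limit in $\alpha$.
\end{proof}

Let $\ell$ be the least such integer. Then $N_X\ge\ell$, and
$E=[N_X=\ell]$ is a nonzero projection in $M$.

\begin{LEM}\label{lem:central}
For every $A\subset X$, the projections $E_j=E\,[N_A=j]$, $0\le j\le\ell$, are
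central in $EME$.
\end{LEM}

\begin{proof}
Put $A'=X\setminus A$, and write a current as $gg'$ with $g\in G^A$,
$g'\in G^{A'}$. The operator $\pi(g')$ commutes with the spectral projections
of $N_A$, so it maps $E_jH$ into the range of $[N_A=j]$. Since $N_X\ge\ell$, we
have
\[
[N_A=j]\le[N_{A'}\ge\ell-j].
\]
The operator $\pi(g)$ commutes with the projection on the right. As
$N_{A'}=\ell-i$ on $E_iH$, it follows that $E_i\pi(gg')E_j=0$ for $i>j$. Taking
adjoints gives the same for $i<j$. Since $\sum_jE_j=E$, each $E_j$ commutes
with all the operators $E\pi(gg')E$, and their span is weakly dense in $EME$.
\end{proof}

\begin{THM}\label{thm:vacuum}
For every factor representation there is a finite union $F$ of atoms such that
$P_{X\setminus F}\ne0$.
\end{THM}

\begin{proof}
The algebra $EME$ is a factor. By Lemma~\ref{lem:central}, $N_A$ equals a
constant $j(A)$ on $EH$, and $j$ is additive. If $m(A)$ is small enough, then
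$P_AE\ne0$ by \eqref{Psmall}, and so $j(A)=0$. Partition $X$ into such sets and
finitely many atoms, and let $F$ be the union of these atoms. Then
$j(X\setminus F)=0$, that is, $P_{X\setminus F}\ge E$.
\end{proof}

\section{The unitary dual of the current group $G^X$}

\subsection{The classification}

\begin{THM}\label{thm:main}
Let $G$ be a connected semisimple Lie group or $O(n,1)$, $n\ge2$, and let
$(X,m)$ be a finite measure space. Let $\psi\colon X_c\to\cC(G)$ be integrable,
and let $(\pi_a)$ be a summable family indexed by the atoms of $X$. Then
\begin{equation}\label{list}
g\longmapsto U^\psi(g|_{X_c})\otimes\bigotimes_a\pi_a(g(a))
\end{equation}
is an irreducible $m$-continuous representation of $G^X$. Two such
representations are equivalent if and only if $\psi=\psi'$ almost everywhere
and $\pi_a\cong\pi'_a$ for all $a$. Every $m$-continuous factor representation
of $G^X$ is a multiple of one of them. In particular, they exhaust the
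irreducible ones.
\end{THM}

\begin{proof}
The restrictions of \eqref{list} to $G^{X_c}$ and $G^a$ are multiples of
$U^\psi$ and $\pi_a$. So the first two assertions follow from Section~3. Now let
$\pi$ be a factor representation, with an adapted character $\chi$.

\emph{Step 1: reduction to a spherical function.} Take $F$ from
Theorem~\ref{thm:vacuum}. The centers of $M_F$ and $M_{X\setminus F}$ lie in
the center of $M$, so both algebras are factors. The group $G^F$ is a finite
power of $G$ and is of type~I. Hence $\pi=\bigotimes_{a\subset F}\pi_a\otimes\pi'$,
where the $\pi_a$ are irreducible and $\pi'$ is a factor representation of
$G^{X\setminus F}$. Replacing $\pi$ by $\pi'$, we may assume that $P\ne0$.

Let $g,h$ be step currents. By Lemma~\ref{lem:gelfand}, the operators
$P^\beta\pi(g)P^\beta$ and $P^\beta\pi(h)P^\beta$ commute for all sufficiently
fine $\beta$. Passing to the limit, we see that the factor $PMP$ is
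commutative. Thus
\[
P\pi(g)P=\Phi(g)P\qquad(g\in G^X)
\]
for a scalar function $\Phi$. Since $P$ is a minimal projection of $M$, the
representation $\pi$ is a multiple of the irreducible representation generated
by a unit vector $v\in PH$, and $\Phi(g)=\langle\pi(g)v,v\rangle$. It remains
to compute $\Phi$.

\emph{Step 2: multiplicativity.} Let $g\in G^A$ and $h\in G^{A'}$, where
$A'=X\setminus A$. Then $P_{A'}$ commutes with $\pi(g)$ and $P_A$ commutes with
$\pi(h)$. Hence $P\pi(g)P_{A'}P_A\pi(h)P=P\pi(gh)P$, that is,
\begin{equation}\label{mult}
\Phi(gh)=\Phi(g)\Phi(h).
\end{equation}
Given a compact set $C\ni e$, use \eqref{small} to choose $\delta_C>0$ such
that $|\Phi(g)-1|\le1/2$ for all $C$-valued currents supported on a set of
measure at most $\delta_C$. On such currents the principal logarithm
$\Log\Phi$ has modulus less than $1$ and is additive over disjoint supports.
If all subsums of a finite family of complex numbers have modulus at most $1$,
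then the sum of their moduli is at most $4$. Therefore, for disjoint sets $B_i$
of total measure at most $\delta_C$,
\begin{equation}\label{variation}
\sum_i\sup_{g\in C}|1-\Phi(g_{B_i})|\le\sum_i\sup_{g\in C}|\Log\Phi(g_{B_i})|\le4 .
\end{equation}

\emph{Step 3: the nonatomic part.} For $A\subset X_c$ and $g\in C$, put
\[
\psi_A(g)=-\sum_{B\in\beta}\Log\Phi(g_B),
\]
where $\beta$ is a partition of $A$ into sets of measure at most $\delta_C$.
Common refinements show that the result depends on neither $\beta$ nor $C$.
Thus $\psi_A$ is a continuous function on $G$, it is additive in $A$, and
$\Phi(g_A)=e^{-\psi_A(g)}$. The bounds \eqref{bounds} follow from \eqref{small}
and \eqref{variation}.

We check that $\psi_A\in\cC(G)$. Condition (C2) follows by taking logarithms,
on small sets, in $\Phi(kg)=\Phi(gk)=\Phi(k)\Phi(g)$, $k\in K^X$. By
\eqref{bounds},
\[
\psi_A(g)=\lim_\beta\sum_{B\in\beta}\bigl(1-\Phi(g_B)\bigr).
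\]
So $\psi_A$ is conditionally negative definite, which is (C1). Finally,
$\langle\pi(g_A)P\pi(h_A)v,v\rangle=\Phi(g_A)\Phi(h_A)$. Computing the left
side by \eqref{average}, \eqref{mult} and Lemma~\ref{lem:mean}, we find that the
two sides of (C3) for $\psi_A$ differ by an element of $2\pi i\mathbb Z$. For
fixed $g,h$ this difference is additive in $A$ and tends to $0$ with $m(A)$.
Hence it vanishes.

Apply Proposition~\ref{prop:cone}, passing to the universal cover if $G$ is
connected. The coordinates of $\psi_A$ with respect to the generators of the
cone are nonnegative, additive in $A$, and tend to $0$ with $m(A)$. They are
therefore finite measures absolutely continuous with respect to $m$. By the
Radon--Nikodym theorem, $\psi_A=\int_A\psi_x\,dm(x)$ with $\psi_x\in\cC(G)$.
Then $\Phi=\Phi^\psi$ on the step currents in $G^{X_c}$, and hence on $G^{X_c}$.

\emph{Step 4: the atoms.} For an atom $a$, let $\pi_a$ be the cyclic
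representation of $G\cong G^a$ generated by $v$. The vector $\pi(g_a)v$ is
fixed by $P_{X\setminus a}$, so $P_a\pi(g_a)v=P\pi(g_a)v\in\CC v$. Thus
$P_a\in M_a$ acts in the space of $\pi_a$ as the projection onto the cyclic
vector, and $\pi_a$ is irreducible. The family $(\pi_a)$ is summable by
\eqref{variation}. By \eqref{mult} and continuity,
\[
\Phi(g)=\Phi^\psi(g|_{X_c})\prod_a\langle\pi_a(g(a))v,v\rangle .
\]
This is a diagonal matrix element of the irreducible representation \eqref{list}.
\end{proof}

\subsection{The group $O(n,1)^X$ and the commutative model}
Let $G=O(n,1)$, and suppose that $m$ has no atoms. For a finite nonnegative
measure $\sigma\ll m$, let $U_\sigma$ be the representation with spherical function
\begin{equation}\label{sph}
\exp\Bigl(-\frac12\int_XQ(g(x))\,d\sigma(x)\Bigr).
\end{equation}

We recall some facts from \cite[Theorem~3.1, Proposition~3.4, \S4.5]{VG}. Write
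the elements of the parabolic subgroup $\mathsf B\subset G$ as triples
$(\epsilon,u,\gamma)\in\RR^*\times O(n-1)\times\RR^{n-1}$. For
$0<\lambda<n-1$, let $\nu^\lambda=c_\lambda|\xi|^{\lambda+1-n}d\xi$ be the
measure on $\RR^{n-1}$ with Fourier transform $|\gamma|^{-\lambda}$. The
complementary series representation $T^\lambda$ can be realized in
$L^2(\nu^\lambda)$, with $\mathsf B$ acting by
$f(\xi)\mapsto|\epsilon|^{\lambda/2}e^{i\langle\xi,\gamma\rangle}f(\epsilon\xi u)$.
If $\lambda=\sum\lambda_i<n-1$, the map $f\mapsto f(\xi_1+\dots+\xi_l)$ is an
isometric intertwiner $T^\lambda\to\bigotimes T^{\lambda_i}$.

Let $\sigma\ne0$, and let $\alpha$ run over the partitions of $(X,\sigma)$ with
cells of measure less than $n-1$. The measures
$\nu_\alpha=\prod_{A\in\alpha}\nu^{\sigma(A)}$ are consistent under summation
of coordinates. Their projective limit $\nu_\sigma$ is the generalized Lebesgue
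measure, and $L^2(\nu_\sigma)$ is the Hilbert inductive limit of the spaces
$L^2(\nu_\alpha)$.

\begin{THM}\label{thm:O}
Let $n\ge2$, and suppose that $m$ has no atoms.
\begin{itemize}
\item[(a)] Every irreducible $m$-continuous unitary representation of
$O(n,1)^X$ is equivalent to $U_\sigma$ for exactly one $\sigma\ll m$. The
measure $\sigma=0$ gives the trivial representation.
\item[(b)] For $\sigma\ne0$, the representation $U_\sigma$ is irreducible on
$\mathsf B^X$. It has a realization in $L^2(\nu_\sigma)$ in which the step
currents of $\mathsf B^X$ act by
\begin{equation}\label{model}
f(\xi)\longmapsto
e^{\frac12\int_X\log|\epsilon|\,d\sigma+i\langle\xi,\gamma\rangle}f(\epsilon\,\xi u).
\end{equation}
\item[(c)] If $(X,m)$ is standard, the class of $U_\sigma$ is invariant under all
$m$-preserving automorphisms of $X$ if and only if $\sigma$ is a constant multiple of $m$.
\end{itemize}
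\end{THM}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:cone}.
By the uniqueness in (a), the class of $U_\sigma$ is invariant exactly when the
density $d\sigma/dm$ is invariant. This gives (c).

For (b), the representations $\bigotimes_{A\in\alpha}T^{\sigma(A)}$ of the
groups $G_\alpha$ combine into a representation $U$ of the step currents in
$L^2(\nu_\sigma)$, which satisfies \eqref{model}. Each $T^\lambda$ is
irreducible on $\mathsf B$, because the multipliers
$e^{i\langle\xi,\gamma\rangle}$ generate a maximal commutative algebra and the
maps $\xi\mapsto\epsilon\xi u$ are transitive on $\RR^{n-1}\setminus\{0\}$.
Hence an operator commuting with all the operators \eqref{model} has a scalar
compression to each $L^2(\nu_\alpha)$, and is itself scalar. It therefore
suffices to find a vector whose matrix element under $U$ is \eqref{sph}.

In the compact picture, the space of $T^\lambda$ is the completion of the space of
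measures on $S^{n-1}$ with finite energy for the kernel
$d(\omega,\omega')^{-\lambda}$, where $d$ is the chordal distance. The
intertwiners above become the direct images under the diagonal maps
$S^{n-1}\to(S^{n-1})^l$. The uniform probability measure $u_\lambda$ is
$K$-fixed, with normalized matrix element $\phi_{\lambda/2}$. Rescale $d$ so
that $\int\log d(\omega,\omega')\,d\omega'=0$; this multiplies the norms of all
the spaces $L^2(\nu_\alpha)$ by one constant. Then
\[
I(\lambda)=\int d(\omega,\omega')^{-\lambda}d\omega'=1+O(\lambda^2),
\]
independently of $\omega$. Put $u_\alpha=\bigotimes_{A\in\alpha}u_{\sigma(A)}$.
If $\beta$ refines $\alpha$, then $u_\alpha$ is a probability measure on
$(S^{n-1})^\beta$, and the potential of $u_\beta$ is constant. Hence
\[
\langle u_\alpha,u_\beta\rangle=\|u_\beta\|^2=\prod_{B\in\beta}I(\sigma(B)),
\]
and the product tends to $1$ along $\beta$. Thus
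$\|u_\alpha-u_\beta\|^2=\|u_\alpha\|^2-\|u_\beta\|^2$, and $u_\beta$ converges
to a unit vector $v$. For a step current $g$, formula \eqref{Q} gives
\[
\langle U(g)v,v\rangle=\lim_\beta\prod_{B\in\beta}\phi_{\sigma(B)/2}(g|_B)
=\exp\Bigl(-\frac12\int_XQ(g(x))\,d\sigma(x)\Bigr).\qedhere
\]
\end{proof}

\section{Groups of continuous currents}

Let $Y$ be a compact Hausdorff space, and let $C(Y,G)_0$ be the identity
component of the group of continuous maps $Y\to G$ with the uniform topology.
Its unitary representations are assumed only to be strongly continuous.

\subsection{Extension to measurable currents}
We use the following published result.

\smallskip
\noindent(F) \emph{Let $(\Omega,\mathbf P)$ be a probability space, and let
$T\colon C(Y,\RR)\to L^0(\mathbf P)$ be linear and continuous for convergence
in probability. Then there are a measurable function $w>0$ on $\Omega$ and a
finite Radon measure $m$ on $Y$ such that
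$\|w\,Tf\|_{L^2(\mathbf P)}\le\|f\|_{L^2(m)}$ for all $f$.}
\smallskip

The Nikishin--Maurey factorization theorem (\cite{Ma}; see also
\cite[Chapter III.H]{Wo}) provides $w$ such that $wT$ is bounded into
$L^2(\mathbf P)$. The little Grothendieck theorem \cite[Chapter 5]{Pi} then provides $m$.

\begin{THM}\label{thm:ext}
Let $G$ be any connected simply connected Lie group, and let $\pi$ be a cyclic
representation of $C(Y,G)_0$. Then there is a finite Radon measure $m$ on $Y$
such that $\pi$ extends to an $m$-continuous representation of the group $G^Y$
of bounded measurable currents. For every finite Radon measure, each element of
$G^Y$ is the limit of a sequence in $C(Y,G)_0$.
\end{THM}

\begin{proof}
Fix a basis $\zeta_1,\dots,\zeta_d$ of the Lie algebra, and put
\[
W_r=\{\exp(t_1\zeta_1)\cdots\exp(t_d\zeta_d):\ |t_j|\le r\}.
\]
Choose $a>b>c>0$ so that the $t_j$ are coordinates near $W_a$, and
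\[
W_b^{-1}W_b\cup W_bW_b^{-1}\subset W_a,\qquad W_cW_c\subset W_b .
\]
Continuous $W_a$-valued currents lie in $C(Y,G)_0$. By Lusin's theorem, applied
to the coordinates, a measurable $W_r$-valued current with $r\le a$ is a limit
in measure of continuous $W_r$-valued currents. Every bounded current is a
finite product of $W_c$-valued ones. This proves the last assertion.

\emph{Step 1: the measure.} Let $v$ be a cyclic unit vector. For each $j$, the
map $f\mapsto\pi(\exp f\zeta_j)$ is a representation of the additive group
$C(Y,\RR)$. By the spectral theorem and Stone's theorem, its cyclic subspace
generated by $v$ is some $L^2(\mathbf P)$, in which $v=1$ and $f$ acts as
multiplication by $e^{iTf}$, with $T$ linear. The operator $T$ is continuous into
$L^0(\mathbf P)$, because $\mathbb E\,e^{itTf}\to1$ for every $t$ as
$\|f\|_\infty\to0$. Let $m$ be the sum of the $d$ measures given by (F).

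If continuous functions $f_k$ are uniformly bounded and tend to $0$ in measure,
then $\pi(\exp f_k\zeta_j)v\to v$. The function $\|\pi(g)v-v\|$ is subadditive in
$g$. Hence $\pi(g_k)v\to v$ for every sequence of continuous $W_a$-valued
currents $g_k\to e$.

Now let $h\in C(Y,G)_0$. For a sufficiently large fixed $N$, the currents
$h^{-1}\exp(f_k\zeta_j/N)h$ are $W_a$-valued and tend to $e$. By subadditivity,
$\pi(\exp f_k\zeta_j)\pi(h)v\to\pi(h)v$. Since $v$ is cyclic,
$\pi(\exp f_k\zeta_j)\to1$ strongly. Consequently,
\begin{equation}\label{local}
\pi(g_k)\to1\ \text{strongly for continuous $W_a$-valued currents }g_k\to e.
\end{equation}

\emph{Step 2: local extension.} Given a measurable $W_b$-valued current $g$,
choose continuous $W_b$-valued currents $g_k\to g$. Apply \eqref{local} to
$g_l^{-1}g_k$ and $g_lg_k^{-1}$. It shows that $\pi(g_k)$ and $\pi(g_k)^*$ are
strongly Cauchy. So $\pi(g_k)$ converges to a unitary operator $\hat\pi(g)$,
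which does not depend on the sequence. A diagonal argument, applied to one
vector at a time, shows that $\hat\pi$ is $m$-continuous on $W_b$-valued
currents. Also $\hat\pi(gh)=\hat\pi(g)\hat\pi(h)$ for $W_c$-valued $g,h$.

\emph{Step 3: global extension.} Each group $G_\alpha$ is simply connected. By
the monodromy principle, the local homomorphism $\hat\pi$ extends uniquely from
the connected neighborhood $W_c^{\alpha}$ to a representation of $G_\alpha$. By
uniqueness, these extensions combine into a representation $\tilde\pi$ of the
step currents.

A sequence of step currents $g_k\to e$ is a product of a fixed number of
sequences of $W_c$-valued step currents tending to $e$. To see this, use the
factorization $g_k(x)\cdot e\cdots e$ where $g_k(x)\in W_c$, and any factorization
of that fixed length elsewhere. Hence $\tilde\pi(g_k)\to1$. As in Step~2,
$\tilde\pi$ now extends to an $m$-continuous representation of $G^Y$. It agrees
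with $\hat\pi$ on $W_c$-valued currents. So it agrees with $\pi$ near the
identity of the connected group $C(Y,G)_0$, and therefore on all of it.
\end{proof}

\subsection{The unitary dual of $C(Y,G)_0$}

\begin{THM}\label{thm:cont}
Let $G$ be a connected simply connected semisimple Lie group, and let
$\psi^1,\dots,\psi^q$ be as in Proposition~{\rm\ref{prop:cone}}. The
equivalence classes of irreducible unitary representations of $C(Y,G)_0$ are in
bijection with the following data:
\begin{itemize}
\item finite nonnegative Radon measures $\sigma_1,\dots,\sigma_q$ on $Y$ without atoms;
\item an at most countable set $S\subset Y$ and a summable family
$(\pi_y)_{y\in S}$ of classes of nontrivial irreducible unitary representations of $G$.
\end{itemize}
These data correspond to the representation
$U(g)\otimes\bigotimes_{y\in S}\pi_y(g(y))$, where $U$ is the cyclic
representation defined by the function
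$\exp\bigl(-\sum_j\int_Y\psi^j(g(y))\,d\sigma_j(y)\bigr)$. Every factor
representation is a multiple of an irreducible one.
\end{THM}

\begin{proof}
By the density assertion of Theorem~\ref{thm:ext}, restriction from $G^Y$ to
$C(Y,G)_0$ changes neither the von Neumann algebras nor the intertwiners of
$m$-continuous representations. Any two sets of data define representations
of the form \eqref{list} for a common Radon measure $m$. So they are irreducible,
and they are equivalent only if the data coincide. Conversely, a factor
representation is quasi-equivalent to each of its cyclic subrepresentations.
Theorems~\ref{thm:ext} and~\ref{thm:main} apply to such a subrepresentation,
and the atoms of a Radon measure are points.
\end{proof}

For a central subgroup $\Gamma$, the group $C(Y,G/\Gamma)_0$ is the quotient of
$C(Y,G)_0$ by its subgroup of $\Gamma$-valued currents. Its dual consists of the
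representations above that are trivial on this subgroup. Note also that $G^X$
with the uniform topology is the connected group $C(Y,G)$, where $Y$ is the
spectrum of $L^\infty(X,m)$.

\begin{COR*}
If a connected semisimple Lie group $G$ has no factor with Lie algebra
$\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$, then every irreducible unitary
representation of $C(Y,G)_0$ is a finite tensor product of evaluation
representations of the universal cover of $G$. In particular, for compact $G$ it
is finite-dimensional.
\end{COR*}

Indeed, $q=0$, and by property~(T) all but finitely many members of a summable
family are trivial. For continuous currents, this removes the hypothesis of norm
continuity from the classification in \cite{NS,JN}.

\section{Appendices}

\subsection{The type I property}
We use Harish-Chandra's bound \cite{HC}. If $K$ is compact and
$\eta\in\widehat K$, then the $\eta$-isotypic subspaces of all irreducible
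unitary representations of $G$ have dimension at most some $d(\eta)<\infty$. For
$O(n,1)$ this follows from the bound for its identity component. For trivial
$\eta$ we may take $d(\eta)=1$, by Lemma~\ref{lem:gelfand}.

\begin{THM}\label{thm:typeI}
Let $G$ be $O(n,1)$ or a connected semisimple Lie group with finite center. Then
every $m$-continuous unitary representation of $G^X$ generates a von Neumann
algebra of type~{\rm I}. If $G$ is also simply connected, the same holds for
every unitary representation of $C(Y,G)_0$.
\end{THM}

\begin{proof}
The second assertion follows from the first by applying Theorem~\ref{thm:ext}
to cyclic summands. For the first, it suffices to find a nonzero projection
$R\in M$ with $RMR$ of type~I, since the argument then applies to every central
summand of $\pi$.

Take $\chi=1$, and let $\ell$ and $E$ be as in Section~4. Since
$[N_\alpha\le\ell-1]$ decreases to $0$, some partition $\alpha$ has distinct
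cells $A_1,\dots,A_\ell$ with $D=E\prod_i(1-P_{A_i})\ne0$. The projection $D$
commutes with $\pi(K^X)$. Choose a nonzero isotypic component of $DH$ under the
subgroup $K^\ell\subset K_\alpha$ corresponding to these cells. Let $R_0$ be
the projection onto it, and let $\eta_1\otimes\dots\otimes\eta_\ell$ be its type.

For $\beta$ refining $\alpha$, consider all tuples $\bB=(B_1,\dots,B_\ell)$ of
cells of $\beta$ with $B_i\subset A_i$. The projections
$D_\bB=E\prod_i(1-P_{B_i})$ are orthogonal, because $N_\beta\le\ell$ on $EH$,
and their sum is $D$. By Lemma~\ref{lem:central} they are central in $EME$, so
their central supports $z_\bB$ in $M$ are also orthogonal. Let $e_\bB$ be the
isotypic projection of $K_\beta$ for the type that is $\eta_i$ at $B_i$ and
trivial at all other cells. Put
\[
R_\beta=\sum_\bB z_\bB\,e_\bB .
\]
On $D_\bB H$ we have $P_B=1$ for every cell $B$ outside $\bB$. Hence
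$R_0D_\bB\le z_\bB e_\bB$, and $R_\beta\ge R_0$. If a tuple $\bB'$ from a finer
partition lies inside $\bB$, then $z_{\bB'}\le z_\bB$ and $e_{\bB'}\le e_\bB$.
So the projections $R_\beta$ decrease to a projection $R\ne0$.

Let $d=\prod_id(\eta_i)$. By Harish-Chandra's bound and the Amitsur--Levitzki
theorem, each algebra $e_\bB\pi(G_\beta)''e_\bB$ satisfies the standard
polynomial identity of degree $2d$. If $x$ is a linear combination of operators
of step currents, then $R_\beta xR_\beta=\sum_\bB z_\bB e_\bB xe_\bB$ and
$x\in\pi(G_\beta)''$ for fine $\beta$. Passing to the strong limit, we see that
the operators $RxR$ satisfy the same identity. The identity is multilinear, so
it holds on their weak closure $RMR$. A von Neumann algebra that is not of
type~I contains matrix algebras of all orders and satisfies no such identity.
Thus $RMR$ is of type~I.
\end{proof}

For groups with infinite center we have proved the type~I property only for
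factor representations, since Lemma~\ref{lem:adapted} uses factoriality.

\subsection{Remark on the spherical function}
In \cite[\S2.3]{VG} the canonical state of $O(n,1)$ is defined through the
derivative of the spherical functions of the complementary series. By
\eqref{Q} it equals $e^{-Q/2}$, so the basic representation is $U_m$. The closed
formula in \cite[\S2.4]{VG} has $\log\cosh r$ in place of $Q$. These functions
are different: $\Delta\log\cosh r=n-1+\cosh^{-2}r$ is not constant, so
$\log\cosh r$ does not satisfy (C3). For this reason the identification of the
commutative model was proved directly in Theorem~\ref{thm:O}(b).

\end{document}
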